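\documentclass[10pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rb}{\bar\rho}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
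\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[A mod 2 Jacquet--Langlands correspondence]{A mod 2 Jacquet--Langlands correspondence for\\ congruence subgroups in the Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F75, 11F80}

\begin{abstract}
We show that systems of Hecke eigenvalues in the mod $2$ cohomology of a cocompact arithmetic Kleinian group, defined by a quaternion algebra over an imaginary quadratic field, reappear in the cohomology of a congruence subgroup in the Bianchi group at the predicted level, and that new systems transfer back. The classes need not lift to characteristic zero. We assume that the algebra ramifies only at odd split primes, and we exclude Eisenstein and dihedral systems. The proof realizes both $3$-manifolds as the fixed sets of two involutions on one $6$-manifold, and compares the two equivariant spectral sequences in a Taylor--Wiles family.
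\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field, and let $D$ be a quaternion division algebra over $K$ of discriminant $\fD$. For an ideal $\fn$ prime to $\fD$, the Eichler orders of level $\fn$ in $M_2(K)$ and in $D$ define hyperbolic $3$-orbifolds $Y_0(\fn)$ and $Y_0^D(\fn)$. When the class number is odd, the first is the quotient of hyperbolic $3$-space by the congruence subgroup $\Gamma_0(\fn)\subset \PGL_2(\OO_K)$. The second is compact, so the two have no common finite cover. Nevertheless, by the theorem of Jacquet and Langlands, every system of Hecke eigenvalues in $H^1(Y_0^D(\fn);\mathbb{C})$ occurs in $H^1(Y_0(\fn\fD);\mathbb{C})$. Calegari and Venkatesh \cite{CV} predict that the same holds for torsion classes. Their programme is also the motivation that Berkove, Lakeland and Rahm give for computing the mod $2$ cohomology of these congruence subgroups \cite{BLR}. We prove the prediction at the prime $2$, under the hypotheses of Theorem~\ref{main}.

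Three methods have been applied to this kind of question:
\begin{itemize}
\item Analytic torsion. Calegari and Venkatesh use it to compare the \emph{orders} of the torsion groups on the two sides. As they point out, this gives no information about Hecke eigenvalues.
\item Galois deformations. Scholze \cite{Sch15} attaches Galois representations to the classes on $Y_0(\fn)$, and the method of Calegari and Geraghty \cite{CG} then describes Hecke algebras. It applies only to systems that are already known to occur.
\item Smith theory. Following Ash \cite{Ash} and Clozel \cite{Clo}, Treumann and Venkatesh \cite{TV} transfer mod $p$ eigenclasses from the fixed group of an automorphism of order $p$ to the ambient group. For $p=2$, this carries classes from either side to $\PGL_2$ over a quadratic extension of $K$, but it does not bring them back.
\end{itemize}

We say that a continuous representation $\rb\colon G_K\to\SL_2(\overline{\F}_2)$ \emph{occurs} in a cohomology group if the group contains a Hecke eigenclass on which $T_v=\tr\rb(\Frob_v)$ for almost all $v$. Every mod $2$ eigenclass on the orbifolds below belongs to a semisimple $\rb$ (Corollary~\ref{galois}). By Dickson's classification, $\rb$ is reducible, or dihedral, or has non-solvable image. We write $\mathbf{N}$ for the absolute norm.

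\begin{theorem}\label{main}
Assume that every prime number dividing $\mathbf{N}\fD$ is odd and splits in $K$, and let $\fn$ be prime to $\mathbf{N}\fD$. Let $\rb\colon G_K\to\SL_2(\overline{\F}_2)$ have non-solvable image.
\begin{enumerate}
\item[(a)] If $\rb$ occurs in $H^1(Y_0^D(\fn);\overline{\F}_2)$, then it occurs in $H^1(Y_0(\fn\fD);\overline{\F}_2)$.
\item[(b)] If $\rb$ occurs in $H^1(Y_0(\fn\fD);\overline{\F}_2)$, but not in $H^1(Y_0(\fn\fd);\overline{\F}_2)$ for any proper divisor $\fd$ of $\fD$, then it occurs in $H^1(Y_0^D(\fn);\overline{\F}_2)$.
\end{enumerate}
\end{theorem}

Note that $K$ is arbitrary, that $\fn$ may be even, and that no lift to characteristic zero is assumed. We know of no earlier result, at any prime, that matches the Hecke eigenvalues of non-liftable classes on such a pair of orbifolds. The restriction to the prime $2$ is inherent in our method. The condition on $\fD$ is the one under which we can quote local--global compatibility for torsion classes.

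For the proof, we choose a quadratic extension $L/K$ in which the primes dividing $\fD$ are inert. The $6$-manifold attached to $\PGL_2$ over $L$ carries the Galois involution $\sigma$ and an Atkin--Lehner involution $\omega$. Up to auxiliary level, the fixed set of $\sigma$ is $Y_0(\fn\fD)$ and that of $\omega\sigma$ is $Y_0^D(\fn)$. In the language of \cite{BLR}, these are the quotients of two $2$-torsion subcomplexes. Thus two equivariant spectral sequences, built from the same cohomology groups, converge to the two sides of Theorem~\ref{main}.

We do not determine their differentials. We compare their Euler characteristics instead, as in Iwasawa's proof of Kida's formula \cite{Iwa}. For a single $3$-manifold these vanish, but they become non-zero in a Taylor--Wiles family. We construct the family by patching as in \cite{CG}, with an ultrafilter as in \cite{Sch18}, and with the twisting device of Khare and Wintenberger for the prime $2$ \cite{KW} (see \cite{AKT} for $2$-adic patching over CM fields). The two Euler characteristics agree because, wherever $\omega$ has the wrong sign, an explicit trace in the Galois representation is a unit $u$ of the Hecke algebra with $\sigma(u)=-u$. The outcome is an identity of characteristic power series, Theorem~\ref{identity}, which implies Theorem~\ref{main}.

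\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects notation and the results that we quote. Section~\ref{sec:fixed} describes the fixed set of a Galois involution. In Section~\ref{sec:patch} we construct the two involutions and patch their spectral sequences. Section~\ref{sec:dim} bounds the support of the $E_2$ pages. In Section~\ref{sec:compare} we compare these pages and prove Theorem~\ref{main}. Section~\ref{sec:example} gives an example.

\section{Preliminaries}\label{sec:prelim}

Let $\OO$ be the ring of integers of a sufficiently large finite extension of $\Q_2$, with uniformizer $\varpi$ and residue field $k$. We take $\rb$ with values in $\SL_2(k)$. Frobenius elements are arithmetic, and $q_v$ is the order of the residue field $k(v)$. For a matrix $a$ in characteristic $2$, we write $a^{(2^j)}$ for the entrywise $2^j$-th power.

\subsection{Cohomology and Hecke operators}\label{ssec:hecke}
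Let $F$ be a totally complex number field, and let $G$ be the group of units modulo centre of a quaternion algebra over $F$, possibly split. A \emph{level} is a compact open subgroup $U=\prod U_v$ of $G(\A_{F,f})$. For a smooth $U$-module $N$ we put
\[
H^i(U;N)=\bigoplus_{g\in G(F)\backslash G(\A_{F,f})/U}H^i\bigl(G(F)\cap gUg^{-1};N\bigr).
\]
This is the cohomology of the orbifold $Y(U)=G(F)\backslash(X\times G(\A_{F,f})/U)$, where $X$ is a product of hyperbolic $3$-spaces. We call $U$ \emph{small} if some $U_v$ is a pro-$\ell$ group with $\ell>2[F:\Q]+1$. Then $G(F)$ acts freely and $Y(U)$ is a manifold.

When $U_v=\PGL_2(\OO_v)$, we have the Hecke operator $T_v$. Let $I_v$ be the Iwahori subgroup and $I_v^1$ the kernel of $I_v\to k(v)^\times$. When $I_v^1\subseteq U_v\subseteq I_v$, we have diamond operators $\langle a\rangle$ for $a\in k(v)^\times$. When $U_v=I_v$, we have the operators $s_v$ and $\omega_v$ given by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\ \pi_v&0\end{smallmatrix}\right)$, where $\pi_v$ is a uniformizer. They satisfy $\omega_v^2=1$ and $(s_v+1)(s_v-q_v)=0$, and
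\[
z_v=s_v\omega_v+\omega_vs_v+(1-q_v)\omega_v
\]
commutes with both. The operator $1+s_v$ is transfer to level $\PGL_2(\OO_v)$ followed by pullback. Let $\delta^*$ be the sum of the two degeneracy maps from level $\PGL_2(\OO_v)$ to level $I_v$, and let $\delta_*$ be the pair of transfers. For odd $q_v$ and coefficients in $k$,
\begin{equation}\label{degeneracy}
\delta_*\delta^*=\begin{pmatrix}0&T_v\\T_v&0\end{pmatrix},\qquad
\delta^*\delta_*=(1+s_v)+\omega_v(1+s_v)\omega_v=z_v\omega_v .
\end{equation}

A subscript $\rb$ denotes localization at the maximal ideal generated by $\varpi$ and the $T_v-\tr\rb(\Frob_v)$, for $v$ outside a sufficiently large finite set. Since mod $2$ cohomology is defined over $\F_2$, the representation $\rb$ occurs in it if and only if $\rb^{(2)}$ does. By strong approximation, $T_v$ acts on $H^0(U;k)$ as $q_v+1$ times a translation, hence as zero. Together with Poincar\'e duality, this gives for $F=K$ and irreducible $\rb$
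\begin{equation}\label{range}
H^0(U;k)_{\rb}=0,\qquad\text{and}\qquad H^i(U;k)_{\rb}=0\ \text{ for } i\geq 3 \text{ if $U$ is small.}
\end{equation}

We will meet ideals $J$ of Hecke operators and cohomology groups $H$ that vary with the level. We call $J$ \emph{negligible} on $H$ if $x^cH=0$ for all $x\in J$, with an exponent $c$ independent of the level away from $2$. If a Hecke-equivariant spectral sequence has a bounded number of rows, then an ideal negligible on the $E_2$ page is negligible on the abutment. This applies to the Hochschild--Serre sequence of a small normal subgroup of $U$, uniformly in the coefficient modules on which that subgroup acts trivially.

\subsection{The equivariant spectral sequence}
Let $\sigma$ be an involution of a manifold $Y$, and let $N$ be an equivariant local system. The equivariant Farrell--Tate cohomology $\Hh^*_\sigma(Y;N)$ is killed by $2$, and restriction to the fixed set $Y^\sigma$ is an isomorphism on it \cite[VII.10, X.7]{Brown}. There is a spectral sequence
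\begin{equation}\label{ess}
E_2^{a,b}=\Hh^a\bigl(\sigma;H^b(Y;N)\bigr)\Longrightarrow \Hh^{a+b}_\sigma(Y;N),
\end{equation}
which is periodic of period $2$ in $a$. If $\sigma$ acts trivially on $Y$ and $N$, and $2N=0$, then $\Hh^0_\sigma(Y;N)=\bigoplus_bH^b(Y;N)$.

\subsection{Galois representations over CM fields}
Here $F$ is a CM field containing an imaginary quadratic field in which $2$ splits, $U$ is a small level for $\PGL_2$ over $F$, and $\rb\colon G_F\to\SL_2(k)$ is absolutely irreducible. Let $S$ be a finite set of prime numbers containing $2$, those ramified in $F$, and those below the level.

\begin{theorem}[{\cite[Theorem 3.1.1]{ACC}, building on \cite{Sch15}}]\label{away}
Let $P$ be a set of odd places above $S$, each of whose residue characteristics splits in an imaginary quadratic subfield of $F$. Assume that $I_w^1\subseteq U_w\subseteq I_w$ for $w\in P$, and that $U_w=\PGL_2(\OO_w)$ if $w\notin P$ is complex conjugate to a place in $P$. Let $\HH$ be the commutative $\OO$-algebra generated by the $T_w$ for $w\nmid S$, the diamond operators at $P$, and the $z_w$ for those $w\in P$ with $U_w=I_w$.

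Then there is an ideal $J$, negligible on $H^*(U;\OO)_{\rb}$, such that $\HH/J$ is zero or a finite local $\OO$-algebra with residue field $k$. There is a continuous lifting $\rho\colon G_{F,S}\to\GL_2(\HH/J)$ of $\rb$ with cyclotomic determinant such that
\begin{enumerate}
\item[(i)] $\tr\rho(\Frob_w)=T_w$ for $w\nmid S$;
\item[(ii)] $\tr\rho(\tau)=\langle a\rangle+\langle a\rangle^{-1}$ if $\tau$ is an inertia element at $w\in P$ with image $a$ in $k(w)^\times$;
\item[(iii)] $\tr\rho(\Phi)=z_w$ for each Frobenius lift $\Phi$ at $w\in P$, if $U_w=I_w$.
\end{enumerate}
\end{theorem}

In \cite{ACC} this is stated for $\GL_2$. To pass to $\PGL_2$, lift $U$ to a neat level of $\GL_2$. The resulting manifold $\widetilde Y$ is a principal bundle over $Y(U)$ under a compact abelian Lie group $C$, a quotient of the id\`ele class group. The Hecke correspondences are $C$-equivariant, so the spectral sequence $H^a(BC;H^b(\widetilde Y))\Rightarrow H^{a+b}(Y(U))$ carries negligible ideals to negligible ideals. We have also used Carayol's theorems \cite{Car}: a lifting of $\rb$ can be defined over the ring of its traces, and is determined by them up to conjugation.

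At $2$ we use the theorem of Caraiani and Newton \cite[Theorem 4.2.15]{CN}. Its hypotheses are satisfied if
\begin{enumerate}
\item[(H1)] after removing any two $2$-adic places of the maximal totally real subfield $F^+$, the remaining local degrees over $\Q_2$ add up to more than $\frac12[F^+:\Q]$;
\item[(H2)] some odd prime splits completely in $F$, and at all places above it $\rb$ is unramified with distinct Frobenius eigenvalues.
\end{enumerate}
It concerns $\GL_2$ at a neat level which is maximal at $2$, with coefficients in the standard lattice $V_\lambda$ of an algebraic representation. It says that, modulo an ideal of bounded nilpotence, the lifting of $\rb$ to the Hecke algebra factors at each $w\mid 2$ through the crystalline lifting ring of weight $\lambda$. That ring is zero or $\OO$-flat of relative dimension $4+[F_w:\Q_2]$ \cite[Theorem 3.3.8]{Kis}. We need only the following consequence.

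\begin{corollary}\label{attwo}
Assume \textup{(H1)} and \textup{(H2)}, and fix the level at $2$, contained in $\prod_{w\mid 2}\PGL_2(\OO_w)$. For each $w\mid 2$ there is a conjugation-invariant quotient $R_w$ of the universal lifting ring of $\rb|_{G_{F_w}}$ over $k$, of dimension at most $3+[F_w:\Q_2]$, with the following property. For every $U$ there are an ideal $J'\subseteq k[T_w: w\nmid S]$, negligible on $H^*(U;k)_{\rb}$, and an $\SL_2$-valued lifting of $\rb$ to the quotient by $J'$, which satisfies \textup{(i)} and factors through the $R_w$.
\end{corollary}

\begin{proof}
We work with $\GL_2$ and pass to $\PGL_2$ as above. By Shapiro's lemma we may make the level maximal at $2$, at the cost of a fixed finite coefficient module. Its composition factors are restrictions of simple algebraic modules. By induction on the highest weight, these lie in the triangulated category generated by finitely many of the $V_\lambda/\varpi$. So the intersection of the ideals given by \cite{CN} for these $\lambda$, taken modulo $\varpi$, is negligible on $H^*(U;k)_{\rb}$. By Carayol's theorem the liftings glue over the quotient. At $w$, the glued lifting lands in the union of the special fibres of the crystalline lifting spaces. This union has dimension at most $4+[F_w:\Q_2]$ and is stable under unramified twists. Hence its part with trivial determinant has dimension at most $3+[F_w:\Q_2]$.
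\end{proof}

\section{The $2$-torsion subcomplex of a Galois involution}\label{sec:fixed}

Let $F$ and $G$ be as in Section~\ref{ssec:hecke}. Let $F'/F$ be a quadratic extension in which the $2$-adic places split, with Galois group $\langle\sigma\rangle$. For a level $U$ over $F'$ and a place $v$ of $F$, put $U_v=\prod_{w\mid v}U_w$. We call $U$ \emph{adapted} if it is small and $\sigma$-stable, and $H^1(\sigma;U_v)$ is trivial for all $v$. The last condition holds if $v$ splits, or if $U_v$ is pro-$\ell$ with $\ell$ odd. By Lang's theorem it also holds if $v$ is inert, $G$ is split at $v$, and $U_v$ is $\PGL_2(\OO_w)$ or $I_w$.

For adapted $U$, the fixed points of $\sigma$ on $G(F'\otimes F_v)/U_v$ form $G(F_v)/U_v^\sigma$. Restricting the kernel function of a $\sigma$-invariant Hecke operator $x$ to these gives a Hecke operator $\Br(x)$ over $F$. The points that are not fixed come in pairs, so modulo $2$ the map $\Br$ is a ring homomorphism, and it kills all $x+\sigma x$. We have $\Br(T_w)=T_v$ for inert $v$. For split $v$ and an operator $x_v$ with integer coefficients, we have $\Br(x_wx_{\sigma w})\equiv x_v \bmod 2$.

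The next proposition and its first corollary are versions of results of Rohlfs \cite{Roh} and of Treumann and Venkatesh \cite{TV}. We include proofs in the form that we need.

\begin{proposition}\label{smith}
Let $U$ be adapted. Then $Y(U)^\sigma=Y(U^\sigma)$. Let $N$ be a finite $\OO$-module on which $U$ acts through a $\sigma$-invariant homomorphism. Then every $\sigma$-invariant Hecke operator $x$, at places where $U$ acts trivially on $N$, acts as $\Br(x)$ on
\[
\Hh^*_\sigma(Y(U);N)\cong\Hh^*_\sigma(Y(U^\sigma);N).
\]
On the right, $\sigma$ acts trivially on the local system. The $\rb$-part of the left side is the $\rb^{(2)}$-part of the right side.
\end{proposition}

\begin{proof}
Let $(y,gU)$ represent a fixed point. There is a unique $\gamma\in G(F')$ with $\gamma\sigma(y,gU)=(y,gU)$, and $\gamma\sigma(\gamma)=1$. The cocycle $g^{-1}\gamma\sigma(g)\in U$ is a coboundary, so after changing $g$ within $gU$ we have $\gamma=g\sigma(g)^{-1}$. Thus $\gamma$ is locally trivial everywhere. By the Hasse principle for quaternion algebras it is a coboundary, and after changing the representative we have $\gamma=1$. Then $y$ and $g$ are fixed, and so is the fibre of the local system. If two fixed pairs differ by an element of $G(F')$, then this element is fixed, because the action is free. Hence $Y(U)^\sigma=Y(U^\sigma)$.

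An invariant operator is a linear combination of correspondences $Y(U)\leftarrow W\to Y(U)$ made of equivariant finite coverings. The part of $W$ over $Y(U)^\sigma$ is the disjoint union of $W^\sigma$ and a space on which $\sigma$ acts freely. The latter has no Tate cohomology, so it does not contribute to the transfer. The former is the correspondence of $\Br(x)$. The last assertion follows from the formulas for $\Br$ and from $\tr\rb(g^2)=(\tr\rb(g))^2$.
\end{proof}

\begin{corollary}\label{basechange}
Let $U$ be any level over $F$, and let $P$ be a finite set of places that split in $F'$, including the $2$-adic ones. Let $\beta$ be the homomorphism of $k$-algebras that sends $T_w$, the diamond operators at $w$ and $z_w$ to the corresponding operators at $v$ when $v$ splits, and $T_w$ to $T_v^2$ when $v$ is inert. Here we use $T_w$ for almost all $w$, and the other operators only above $P$.

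There is a small level $U'$ over $F'$, with $U'_w=U_v$ for $w\mid v\in P$, such that the image under $\beta$ of an ideal negligible on $H^*(U';k)$ generates an ideal negligible on $H^*(U;k)$. The same holds for the $\rb$-parts. In particular, if $\lambda$ is a system of eigenvalues in $H^*(U;k)$, then $\lambda\circ\beta$ is one in $H^*(U';k)$.
\end{corollary}

\begin{proof}
Consider the places outside $P$ where $F'/F$, $G$ or $U$ is ramified, and one more place of large residue characteristic. At these, let $U'_v$ be a $\sigma$-stable open pro-$\ell$ subgroup whose fixed group is a normal subgroup of $U_v$. At the other places outside $P$, take the standard maximal compact subgroups. Then $U'$ is adapted and $U'^\sigma$ is normal in $U$.

Annihilators are defined over $\F_2$. Over $\F_2$ we have $\beta(x)=\Br(x\,\sigma(x))$, since both sides are ring homomorphisms and they agree on generators. If $x$ kills $H^*(U';\F_2)$, then so does $x\,\sigma(x)$. By \eqref{ess} and Proposition~\ref{smith}, a bounded power of $\beta(x)$ kills $H^*(U'^\sigma;\F_2)$. The Hochschild--Serre sequence gives the same for $U$. For the $\rb$-parts, first multiply $x$ by an operator outside the maximal ideal of $\rb$ that kills the other summands.
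\end{proof}

From now on $K$, $D$ and $\fn$ are as in Theorem~\ref{main}. We let the index $*$ run over the divisors $\fd$ of $\fD$ and the symbol $D$, and put $Y_\fd=Y_0(\fn\fd)$ and $Y_D=Y_0^D(\fn)$.

\begin{corollary}\label{galois}
For every system of eigenvalues $(a_v)$ in $H^i(Y_*;\overline{\F}_2)$ there is a continuous semisimple $\rb\colon G_K\to\SL_2(\overline{\F}_2)$ with $\tr\rb(\Frob_v)=a_v$ for almost all $v$.
\end{corollary}

\begin{proof}
Let $K_1$ be an imaginary quadratic field in which $2$ splits and the primes dividing $\mathbf{N}\fD$ are inert. Then $KK_1$ splits $D$. Corollary~\ref{basechange} and \cite[Theorem I.3]{Sch15} give a representation of $G_{KK_1}$. Its induction to $G_K$ has characteristic polynomial $(X^2+a_vX+1)^2$ at almost every $\Frob_v$, whether $v$ is split or inert. So the induction has trace zero. By the linear independence of irreducible characters, its semisimplification has the form $\rb\oplus\rb$.
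\end{proof}

Now fix $\rb$ with non-solvable image. For each $*$ such that $\rb$ occurs in $H^1(Y_*;k)$, fix an eigenclass. Call a prime number $\ell\geq 11$ \emph{regular} if it is unramified in $K$ and prime to $\mathbf{N}(\fn\fD)$, and if for all $v\mid\ell$ the following holds: $\rb$ is unramified at $v$, and $\tr\rb(\Frob_v)$ is non-zero and is the eigenvalue of $T_v$ on each of the chosen classes. In $\SL_2(k)$, a non-zero trace means distinct eigenvalues.

\begin{lemma}\label{auxiliary}
Let $Y'_*$ arise from $Y_*$ by imposing level $I_v$ or $I_v^1$ at all places above a finite set of regular primes. Then $\rb$ occurs in $H^1(Y'_*;k)$ if and only if it occurs in $H^1(Y_*;k)$.
\end{lemma}

\begin{proof}
Let $Y''_*$ have level $I_v$ at all these places. Choose $K_1$ as in the previous proof, with the given regular primes split as well. Corollary~\ref{basechange} and Theorem~\ref{away} show two things about $\rb$-parts. On $Y'_*$, each eigenvalue $\alpha$ of a diamond operator satisfies $\alpha+\alpha^{-1}=0$, so $\alpha=1$. On $Y''_*$, each $z_v$ is invertible.

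By \eqref{range}, $H^1(Y''_*;k)_{\rb}$ is the space of invariants of the diamond operators in $H^1(Y'_*;k)_{\rb}$. As these operators commute and are unipotent, the two spaces vanish together. By \eqref{degeneracy}, the chosen eigenclass on $Y_*$ has non-zero pullback to $Y''_*$. Conversely, by \eqref{degeneracy} again, the automorphism $\prod z_v\omega_v$ of $H^1(Y''_*;k)_{\rb}$ factors through a sum of copies of $H^1(Y_*;k)_{\rb}$.
\end{proof}

\section{Patching the equivariant spectral sequences}\label{sec:patch}

\subsection{Auxiliary primes}
The image $\Gamma$ of $\rb$ is conjugate to a simple group $\SL_2(\F_{2^f})$ with $f\geq2$. Let $\ad=M_2(k)$ be the adjoint representation. Its invariants are the scalars, every non-zero submodule contains the scalars, and $H^1(\Gamma;\ad)=0$ \cite[Lemma 4.3]{KW}.

Let $K_{\rb}$ be the Galois closure over $\Q$ of the field cut out by $\rb$, and let $\Gamma'=\Gal(K_{\rb}/K)$. Through $\rb$ and its conjugate, $\Gamma'$ embeds in $\Gamma\times\Gamma$. By Goursat's lemma, either the embedding is onto or both projections are isomorphisms. In both cases $\Gamma'$ is perfect and $H^1(\Gamma';\ad)=0$.

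\begin{lemma}\label{regular}
Let $E/\Q$ be a finite solvable Galois extension. Each conjugacy class in $\Gal(E/\Q)$ is the Frobenius class of infinitely many regular primes.
\end{lemma}

\begin{proof}
We may assume $K\subseteq E$, so that $E\cap K_{\rb}=K$. We claim that there is $y\in\Gamma'$ with both projections of order $3$, commuting with an element $\iota\in\Gal(K_{\rb}/\Q)\setminus\Gamma'$ of $2$-power order. If $\Gamma'=\Gamma\times\Gamma$, let $\iota$ be a complex conjugation and take $y=y_1\cdot\iota y_1\iota^{-1}$, with $y_1$ of order $3$ in the first factor. If $\Gamma'\cong\Gamma$, then all its elements of order $3$ are conjugate. So any such $y$ commutes with some element outside $\Gamma'$, and we take for $\iota$ an odd power of that element. Almost all primes with Frobenius $y$ or $y\iota$ are regular. Now apply Chebotarev's theorem to $EK_{\rb}$.
\end{proof}

Choose a regular prime $\ell_0\equiv-1\bmod 8\mathbf{N}\fn$ such that $-\ell_0$ is a non-residue modulo each prime dividing $\mathbf{N}\fD$. Put
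\[
L=K(\sqrt{-\ell_0}),\qquad \Gal(L/K)=\langle\sigma\rangle .
\]
The places dividing $2\fn$ split in $L$, those dividing $\fD$ are inert, and those dividing $\ell_0$ are the only ones that ramify.

Let $S$ be a finite set of prime numbers that contains the divisors of $2\ell_0\mathbf{N}(\fn\fD)$ and the primes ramified in $K_{\rb}$, and is so large that $\OO_K[1/S]$ is a principal ideal domain. We also write $S$ for the set of places of $K$ above it, and $t$ for their number. The group $\OO_K[1/S]^\times$ has rank $t$, so by Kummer theory $H^1(G_{K,S};k)$ has dimension $t+1$.

For $n\geq1$, let $K_n$ be obtained from $K$ by adjoining all $2^n$-th roots of all elements of $\OO_K[1/S]^\times$. This is a Galois $2$-extension of $\Q$. It is unramified outside $S$, and it contains $L$ and the $2^n$-th roots of unity.

\begin{lemma}\label{TW}
There is an integer $m\geq2$ and, for each $n$, a set $Q_n$ of $m$ places of $K$ with the following properties. It consists of the places above $m/2$ regular primes outside $S$ that split completely in $K_n$. The kernel of
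\[
H^1(G_{K,S};\ad)\longrightarrow\bigoplus_{v\in Q_n}H^1(K_v;\ad)
\]
has dimension at most $t+1$.
\end{lemma}

\begin{proof}
The classes that vanish on $G_{K_n}$ form $\mathrm{Hom}(\Gal(K_n/K),k)$, which has dimension at most $t+1$. It suffices to detect any other class $\xi$ at one prime of the stated kind, and then to take $m/2=1+\dim H^1(G_{K,S};\ad)$.

Since $H^1(\Gamma';\ad)=0$, the restriction of $\xi$ to $G_{K_nK_{\rb}}$ is a non-zero homomorphism. Its image spans a submodule of $\ad$, which contains the scalars. With $y$ as in the previous proof, the scalars do not lie in $(y-1)\ad$. Hence some lift $g\in G_{K_n}$ of $y$ has $\xi(g)\notin(y-1)\ad$. Apply Chebotarev's theorem to $g$.
\end{proof}

\subsection{The two involutions}
For $\fd\mid\fD$, let $U_n(\fd)$ be the level for $\PGL_2$ over $L$ which is $I_w^1$ above $\ell_0$, is $I_w$ above $Q_n$, and is the Eichler level $\fn\fd$ elsewhere. It is adapted. Let $Z_n(\fd)$ be the corresponding $6$-manifold. Let $Y_{*,n}$ arise from $Y_*$ by imposing level $I_v^1$ above $\ell_0$ and level $I_v$ at $Q_n$.

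For $v\mid\fD$, we now write $s_v,\omega_v,z_v$ for the operators at the unique place $w$ of $L$ above $v$, whose residue field has $q_v^2$ elements. We take the uniformizer in $K_v$. Then $\omega=\prod_{v\mid\fD}\omega_v$ is an involution of $Z_n(\fD)$ that commutes with $\sigma$.

\begin{lemma}\label{involutions}
We have $Z_n(\fd)^\sigma=Y_{\fd,n}$ and $Z_n(\fD)^{\omega\sigma}=Y_{D,n}$. Proposition~\ref{smith} applies to both involutions.
\end{lemma}

\begin{proof}
The first case is Proposition~\ref{smith} for $\PGL_2$. For the second, choose an isomorphism $D\otimes L\cong M_2(L)$. The Galois action coming from $D$ has the form $g\mapsto b\sigma(g)b^{-1}$ for a cocycle $b\in\PGL_2(L)$.

At $v\mid\fD$, the square of the matrix defining $\omega_v$ is a uniformizer, which is not a norm from $L_w$. So the cocycle $\omega_v$ defines the division algebra. Hence $b$ and $\omega$ have the same class at every place, and $b=h\omega\sigma(h)^{-1}$ for some $h\in\PGL_2(\A_{L,f})$. Right translation by $h$ identifies the Galois involution for $D$ at level $hU_n(\fD)h^{-1}$ with $\omega\sigma$ on $Z_n(\fD)$.

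It remains to look at the level at $v\mid\fD$. The twisted action on $I_w/I_w^1=\F_{q_v^2}^\times$ is $x\mapsto x^{-q_v}$, which has trivial $H^1$. So the level is adapted. The fixed group of the twisted action on $I_w$ is the image of the units of the maximal order of $D_v$.
\end{proof}

To treat the cases together, we attach to $*=\fd$ the manifold $Z_n(\fd)$ with the involution $\theta=\sigma$. To $*=D$ we attach $\fd=\fD$ and $\theta=\omega\sigma$.

\subsection{Passage to the limit}
Put $\Delta_n=(\Z/2^n)^m$, $\Lambda=\OO[[\Z_2^m]]$ and $\bar\Lambda=\Lambda/\varpi$. The ring $\bar\Lambda$ is a power series ring over $k$ in $m$ variables. Choose a surjection $k(v)^\times\to\Z/2^n$ for each $v\in Q_n$. Using it at both places of $L$ above $v$, we get a $\sigma$-invariant homomorphism $U_n(\fd)\to\Delta_n$. So every finite $\Lambda$-module $N$ defines, for large $n$, a local system on $Z_n(\fd)$ and by restriction on $Y_{*,n}$.

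Fix a non-principal ultrafilter on the indices $n$. Let
\[
\cZ^i_\fd(N),\qquad \cT^i_*(N),\qquad \cY^i_*(N)
\]
be the ultraproducts of $H^i(Z_n(\fd);N)_{\rb}$, of $\Hh^i_\theta(Z_n(\fd);N)_{\rb}$ and of $H^i(Y_{*,n};N)_{\rb^{(2)}}$, respectively. They have long exact sequences in $N$. By \eqref{range}, $\cY^i_*=0$ for $i\neq1,2$. Applying \eqref{ess} to the manifolds and to their fixed sets, we obtain
\begin{equation}\label{twoss}
\Hh^a\bigl(\theta;\cZ^b_\fd(N)\bigr)\Longrightarrow\cT^{a+b}_*(N),\qquad
\Hh^a\bigl(\Z/2;\cY^b_*(N)\bigr)\Longrightarrow\cT^{a+b}_*(N),
\end{equation}
where the action in the second sequence is trivial. If $\varpi N=0$, then $\cT^0_*(N)=\cY^1_*(N)\oplus\cY^2_*(N)$.

All these groups are finite. Indeed, by Theorem~\ref{away} the operators $z_w$ above $Q_n$ are invertible on $H^*(Z_n(\fd);k)_{\rb}$. By \eqref{degeneracy}, the dimension of this space is at most $4^m$ times that of the cohomology without level at $Q_n$. So $\cZ^i_\fd(k)$ is finite, hence so are $\cT^i_*(k)$ and $\cY^i_*(k)$. The long exact sequences give the general case.

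We extend the three functors to finitely generated $\Lambda$-modules by taking inverse limits over the finite quotients. Inverse limits of finite groups are exact, so with the Artin--Rees lemma we retain the long exact sequences, \eqref{twoss} and the decomposition of $\cT^0_*$. The values at $\Lambda$ and $\bar\Lambda$ are finitely generated over $\Lambda$. This follows by dividing $\Lambda$ by a regular system of parameters, one at a time, and using the topological Nakayama lemma.

\subsection{The patched Hecke algebra}
Fix $\fd$. Let $\HH_n$ be the polynomial ring over $\OO[\Delta_n]$ in the $T_w$ for $w\nmid S\cup Q_n$ and the $z_v$ for $v\mid\fd$. The involution $\sigma$ permutes the $T_w$, and fixes the $z_v$ and $\OO[\Delta_n]$. The ring $\prod_n\HH_n$ contains $\Lambda$ and acts on $\bigoplus_b\cZ^b_\fd(\Lambda)$. Let $\bT=\bT_\fd$ be its image. This is a finite commutative $\Lambda$-algebra with an involution $\sigma$, and $\theta$ acts $\sigma$-semilinearly on each $\cZ^b_\fd(\Lambda)$.

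Apply Theorem~\ref{away}, with $P$ the set of places above $\fd$ and $Q_n$, at the level obtained by replacing each $I_w$ above $Q_n$ by the kernel of $I_w\to\Z/2^n$. Universal coefficients and the Hochschild--Serre sequence give ideals $J_n\subseteq\HH_n$ that are negligible on $H^*(Z_n(\fd);N)_{\rb}$, uniformly in $n$ and $N$. They also give liftings
\[
\rho_n\colon G_{L,S\cup Q_n}\longrightarrow\GL_2(\HH_n/J_n)
\]
satisfying (i)--(iii). We replace $J_n$ by $J_n+\sigma J_n$.

The ideal $\prod J_n$ maps into the nilradical of $\bT$. So the $\rho_n$ combine to a homomorphism of abstract groups $\rho\colon G_L\to\GL_2(\bT^{\mathrm{red}})$ with cyclotomic determinant. Its image spans the matrix algebra, by Nakayama's lemma. By (i) and Chebotarev's theorem, each $\rho_n$ satisfies the following relation, and hence so does $\rho$:
\begin{equation}\label{semilinear}
\sigma(\tr\rho(g))=\tr\rho(\gamma g\gamma^{-1})\qquad\text{for } g\in G_L,\ \gamma\in G_K\setminus G_L .
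\end{equation}

For $v\mid\fd$, choose a Frobenius lift $\phi_v\in G_{K_v}$, and an inertia element $\tau_v$ that generates the maximal pro-$2$ quotient of inertia. Then $\phi_v\notin G_L$ and $\tau_v\in G_L$. By (ii), inertia at $v$ acts unipotently in $\rho_n$, so it acts through that quotient. Put $\nu_v=\rho(\tau_v)-1$. Using (ii) and (iii), we get
\begin{equation}\label{local}
\nu_v^2=0,\qquad \rho(\phi_v^{\pm1}\tau_v\phi_v^{\mp1})=1+q_v^{\pm1}\nu_v,\qquad \tr\rho(\phi_v^2)=z_v .
\end{equation}

\section{The support of the $E_2$ page}\label{sec:dim}

Let $\bA$ be the reduced quotient of $\bT/(\varpi,\ x+\sigma x: x\in\bT)$. Its spectrum is the locus in characteristic $2$ that is fixed by $\sigma$.

\begin{proposition}\label{dimension}
We have $\dim\bA\leq m-1$. For $v\mid\fd$, the quotient of $\bA$ by $z_v$ and the entries of $\nu_v$ has dimension at most $m-2$.
\end{proposition}

\begin{proof}
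We may assume that the ring in question is non-zero.

\emph{Step 1: the places above $2$.}
Let $F$ be the compositum of $L$ with a totally real multiquadratic field of degree $8$ that is linearly disjoint from $L$ and in which $2$ splits completely. Then $F$ satisfies (H1), and it satisfies (H2) by Lemma~\ref{regular}. Its $2$-adic completions are those of $K$.

Apply Corollary~\ref{basechange} three times, starting from the level used to define $\rho_n$, and then apply Corollary~\ref{attwo} over $F$. Let $\bar J_n\subseteq\HH_n$ be generated by $\varpi$, by $J_n$ and by the image of the ideal $J'$ so obtained. Modulo $\bar J_n$, the restriction $\rho_n|_{G_F}$ has the same traces as the lifting in Corollary~\ref{attwo}. Therefore, for each place $v\mid2$ of $K$, the restriction $\rho_n|_{G_{K_v}}$ factors through a ring $R_v$ that is independent of $n$ and has dimension at most $3+[K_v:\Q_2]$.

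The elements of $\prod\bar J_n$ act nilpotently on $\cZ^b_\fd(\bar\Lambda)$, hence on its submodule $\cZ^b_\fd(\Lambda)/\varpi$. Since $\bT$ acts faithfully on the finitely generated module $\bigoplus_b\cZ^b_\fd(\Lambda)$, they are nilpotent in $\bT/\varpi$.

Put $A_n=\HH_n/(\bar J_n,\ x+\sigma x)$. The map $y\mapsto y\,\sigma(y)$ is additive modulo elements of the form $x+\sigma x$. So if $y$ lies in the ideal generated by such elements, then $y\,\sigma(y)$ is a single such element. Consequently $\prod\HH_n\to\bA$ factors through a surjection $\prod A_n\to\bA$. It even factors through the ultraproduct of the local rings $A_n$, so $\bA$ is local with residue field $k$.

\emph{Step 2: descent to $K$.}
Over $A_n$, the lifting $\rho_n$ has determinant $1$ and its trace is invariant under $G_K$. By Carayol's theorem, for each $g\in G_K$ there is a unique $a(g)\in\PGL_2(A_n)$ with $\rho_n(ghg^{-1})=a(g)\rho_n(h)a(g)^{-1}$ for all $h\in G_L$. In characteristic $2$, the formula $a\mapsto a^{(2)}/\det a$ defines a homomorphism $\PGL_2\to\SL_2$. Composing with a further power of Frobenius, we obtain a continuous lifting
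\[
\rho'_n\colon G_{K,S\cup Q_n}\to\SL_2(A_n)\quad\text{of }\rb,\qquad\text{with }\ \rho'_n|_{G_L}=\rho_n^{(|k|)} .
\]
The $|k|$-th power map is a $k$-algebra endomorphism of $A_n$, so $\rho'_n$ still factors through $R_v$ for $v\mid2$.

For odd $v\in S$, let $R_v$ be the ring of all $\SL_2$-valued liftings of $\rb|_{G_{K_v}}$ to $k$-algebras. It has dimension $3$ \cite[Theorem 4.1]{DHKM}. Thus $R^{\mathrm{loc}}=\widehat\bigotimes_{v\in S}R_v$ has dimension at most $3t+2$.

\emph{Step 3: counting generators.}
Consider tuples $(r,(\alpha_v)_{v\in S})$ over complete local $k$-algebras. Here $r$ is a $\GL_2$-valued lifting of $\rb$ to $G_{K,S\cup Q_n}$, each $\alpha_v$ is a matrix congruent to $1$, and each $\alpha_v^{-1}r|_{G_{K_v}}\alpha_v$ factors through $R_v$. Let $R_n$ represent such tuples up to the equivalence $(r,\alpha_v)\sim(\gamma r\gamma^{-1},\gamma\alpha_v)$, for $\gamma$ congruent to $1$.

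Let $h$ be the dimension of the kernel of $H^1(G_{K,S\cup Q_n};\ad)\to\bigoplus_{v\in S}H^1(K_v;\ad)$, and put $h_v=\dim H^0(K_v;\ad)$. Computing the relative tangent space shows that $R_n$ is topologically generated over $R^{\mathrm{loc}}$ by $h+\sum_{v\in S}h_v-1$ elements.

We evaluate this with the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}. The module $\ad$ is its own Cartier dual, so the global $H^0$ terms cancel. The complex place contributes $-4$, and each place in $Q_n$ contributes $2$. The dual Selmer group is the kernel in Lemma~\ref{TW}. Therefore
\[
h+\sum_{v\in S}h_v\leq (t+1)-4+2m .
\]
So all the $R_n$ are quotients of one power series ring $R_\infty$ in $t+2m-4$ variables over $R^{\mathrm{loc}}$, and
\begin{equation}\label{Rinfty}
\dim R_\infty\leq 4t+2m-2 .
\end{equation}

\emph{Step 4: twisting.}
The ring $\OO_K[1/S]$ is principal, and its units are $2^n$-th powers modulo each place in $Q_n$. By class field theory there is a surjection $\chi_n\colon G_{K,S\cup Q_n}\to(\Z/2^n)^m$ that is trivial on $G_{K_v}$ for all $v\in S$. We regard it as a character with values in the group ring $k[y_1,\dots,y_m]/(y_i^{2^n})$.

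Let $\alpha_v=1+x_v$ for $v\in S$. The entries of the matrices $x_v$ are independent variables, except that one diagonal entry of one $x_v$ is zero. The tuple $(\rho'_n\otimes\chi_n,(\alpha_v))$ defines local homomorphisms
\[
R_\infty\twoheadrightarrow R_n\longrightarrow B_n=A_n[[x,y]]/(y_i^{2^n}).
\]
Let $\fm$ be the maximal ideal of $R_\infty$. We claim that a power of Frobenius independent of $n$ kills the maximal ideal of $B_n/\fm B_n$.

Over this quotient, the tuple is equivalent to $(\rb,(1))$. Taking determinants gives $\chi_n^2=1$, so $y_i^2=0$. Taking traces then gives $(\tr\rho_n(g)-\tr\rb(g))^{2|k|}=0$ for $g\in G_L$. The algebra $A_n$ is generated by these traces and by the diamond operators, and by (ii) we have $(\langle a\rangle-1)^2=\langle a\rangle\tr\rho_n(\tau)$ with $\tr\rb(\tau)=0$. So a fixed $k$-linear power of Frobenius kills the image of the maximal ideal of $A_n$, and takes $\rho'_n\otimes\chi_n$ to $\rb$. It therefore takes the $\alpha_v$ to a common matrix that commutes with $\rb$. This matrix is a scalar with a diagonal entry equal to $1$, which proves the claim.

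Coefficient by coefficient, $\prod A_n\to\bA$ extends to a surjection $\prod B_n\to\bA[[x,y]]$. This gives a local homomorphism $R_\infty\to\bA[[x,y]]$ of Noetherian local rings. Since $\fm$ is finitely generated, the claim shows that the closed fibre has dimension $0$. By \eqref{Rinfty},
\[
\dim\bA+(4t-1)+m\leq 4t+2m-2 ,
\]
which is the first assertion.

For the second assertion, divide each $A_n$ by $z_v$ and the entries of $\rho_n(\tau_v)-1$. Then $\rho'_n$ is unramified at $v$, and $(\tr\rho'_n(\phi_v))^2=\tr\rho'_n(\phi_v^2)=0$. These conditions define a quotient of $R_v$ of dimension $2$. Using it in place of $R_v$ lowers the bound by one.
\end{proof}

\begin{corollary}\label{support}
Let $M$ be a finitely generated $\bT$-module with a $\sigma$-semilinear involution $\theta$. Then $\Hh^a(\theta;M)$ is a finitely generated $\Lambda/2$-module whose support has dimension at most $m-1$.
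\end{corollary}

\begin{proof}
It is a module over $\bT^\sigma$, and it is killed by the ideal $\mathfrak{t}=\{x+\sigma x: x\in\bT\}$, which contains $2$. As $\bT$ is finite over $\bT^\sigma$, we have $\dim\bT^\sigma/\mathfrak{t}=\dim\bT/\mathfrak{t}\bT=\dim\bA$.
\end{proof}

\section{Comparison of the two spectral sequences}\label{sec:compare}

We first determine the abutments. Put $M_*=\cY^2_*(\Lambda)$.

\begin{lemma}\label{abutment}
The module $M_*$ has no $\varpi$-torsion, and $M_*/\varpi$ is the cokernel of a square matrix over $\bar\Lambda$ with non-zero determinant $f_*$. We have $\cT^0_*(\Lambda)=M_*/2$ and $\cT^1_*(\Lambda)=0$. Moreover, $\rb$ occurs in $H^1(Y_*;k)$ if and only if $M_*\neq0$, that is, if and only if $f_*$ is not a unit.
\end{lemma}

\begin{proof}
By Corollary~\ref{support} and the first sequence in \eqref{twoss}, each $\cT^i_*(\Lambda)$ is supported in dimension at most $m-1$. By the long exact sequence, the same holds for $\cT^0_*(\bar\Lambda)=\cY^1_*(\bar\Lambda)\oplus\cY^2_*(\bar\Lambda)$. So both summands are torsion $\bar\Lambda$-modules.

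The functor $\cY^1_*$ is left exact, so $\cY^1_*(\bar\Lambda)$ is also torsion-free, and hence zero. The long exact sequence for multiplication by $\varpi$ now gives $\cY^1_*(\Lambda)=0$ and $M_*[\varpi]=0$. Thus the second sequence in \eqref{twoss} has the single row $b=2$, which gives the stated values of $\cT^i_*(\Lambda)$.

On finitely generated $\bar\Lambda$-modules, $\cY^2_*$ is right exact and the other $\cY^i_*$ vanish on free modules. Hence $\cY^{2-j}_*(N)=\mathrm{Tor}_j^{\bar\Lambda}(M_*/\varpi,N)$. As $\cY^0_*=0$, the torsion module $M_*/\varpi$ has projective dimension at most $1$. So its minimal presentation is a square matrix with non-zero determinant, of size $\dim\cY^1_*(k)$. By Lemma~\ref{auxiliary}, this size is positive exactly when $\rb$ occurs in $H^1(Y_*;k)$.
\end{proof}

Fix a height one prime of $\bar\Lambda$, with preimage $\fp$ in $\Lambda$. For $M$ and $\theta$ as in Corollary~\ref{support}, we can define
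\[
h_\theta(M)=\operatorname{length}_{\Lambda_\fp}\Hh^0(\theta;M)_\fp-\operatorname{length}_{\Lambda_\fp}\Hh^1(\theta;M)_\fp .
\]
By the exact hexagon, $h_\theta$ is additive in short exact sequences. Also $h_{-\theta}=-h_\theta$. In particular $h_\theta$ vanishes on modules killed by $2$, and hence on those killed by a power of $2$. So it depends only on $M[1/2]$, and we regard it as an additive function of finitely generated $\bT[1/2]$-modules with a semilinear involution.

The differentials in \eqref{twoss} change the parity of the total degree. So, whatever they are, Lemma~\ref{abutment} gives
\begin{equation}\label{euler}
\operatorname{ord}_\varpi(2)\cdot\operatorname{ord}_\fp(f_*)=\sum_b(-1)^b\,h_\theta\bigl(\cZ^b_\fd(\Lambda)\bigr).
\end{equation}

For the rest of this section, $\bT=\bT_\fD$. The next lemma is the arithmetic reason for the correspondence.

\begin{lemma}\label{unit}
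Let $V$ be a finitely generated $\bT[1/2]$-module with a semilinear involution $\sigma$. Suppose that there are places $v_1,v_2$ dividing $\fD$ and signs $\epsilon_1=-\epsilon_2$ such that $z_{v_i}$ acts on $V$ as $\epsilon_i(1+q_{v_i}^2)$. Then $h_\sigma(V)=0$.
\end{lemma}

\begin{proof}
Let $R$ be the reduced quotient of the image of $\bT$ in $\mathrm{End}(V)$. It has no $2$-torsion. After filtering $V$ by the powers of the nilradical, we may assume that $V=M[1/2]$ for a finitely generated $R$-module $M$ with a semilinear involution.

The groups $\Hh^a(\sigma;M)_\fp$ are the direct sums of the $\Hh^a(\sigma;M_\eta)$, where $\eta$ runs over the primes of $R$ above $\fp$ that lie in $\mathrm{Spec}\,\bA$. For each such $\eta$ we will find a unit $u\in R_\eta$ with $\sigma(u)=-u$. Multiplication by $u$ then identifies $\Hh^0(\sigma;M_\eta)$ with $\Hh^1(\sigma;M_\eta)$, and the lemma follows.

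We write $q_i,\phi_i,\tau_i,\nu_i$ for the data at $v_i$. The prime $\eta$ contains $z_{v_i}$, and $\dim R/\eta=m-1$. By the second part of Proposition~\ref{dimension}, $\nu_i$ is non-zero modulo $\eta$. So its kernel and image modulo $\eta$ are the same line $l_i$. As $\rho$ is irreducible modulo $\eta$, we may conjugate the pair $(\phi_2,\tau_2)$ by an element of $G_L$ so that $l_1\neq l_2$. Put
\[
A=\rho(\phi_1\phi_2),\qquad u=\tr(\nu_1A\nu_2).
\]

\emph{The element $u$ is a unit.}
Since $l_1\neq l_2$, we have $\tr(\nu_1\nu_2)\notin\eta$. By \eqref{semilinear} with $\gamma=\phi_1$, and by \eqref{local},
\[
\sigma(\tr(\nu_1\nu_2))=q_1q_2^{-1}\tr(\nu_1A\nu_2A^{-1}).
\]
This is again outside $\eta$, so $l_1\neq Al_2$. Hence, modulo $\eta$, the operator $\nu_1A\nu_2$ has image $l_1$ and is non-zero on $l_1$. So $u\notin\eta$.

\emph{We have $\sigma(u)=-u$.}
At each minimal prime of $R_\eta$, the matrix $\nu_i$ is non-zero and nilpotent, and $\rho(\phi_i^2)$ conjugates it to $q_i^2\nu_i$. So the eigenvalue of $\rho(\phi_i^2)$ on the image of $\nu_i$ is $q_i^2$ times its eigenvalue on the cokernel. Their sum is $\epsilon_i(1+q_i^2)$, and we are in characteristic zero. Therefore, in $M_2(R_\eta)$,
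\[
\rho(\phi_i^2)\,\nu_i=\epsilon_iq_i^2\,\nu_i,\qquad \nu_i\,\rho(\phi_i^2)=\epsilon_i\,\nu_i .
\]
Put $A'=\rho(\phi_2\phi_1)=\rho(\phi_2^2)A^{-1}\rho(\phi_1^2)$. Conjugation by $\gamma=\phi_1^{-1}$ replaces $\nu_1$, $A$ and $\nu_2$ by $q_1^{-1}\nu_1$, $A'$ and $q_2A'^{-1}\nu_2A'$. So \eqref{semilinear} gives
\[
\sigma(u)=q_1^{-1}q_2\tr(\nu_2A'\nu_1)=\epsilon_1\epsilon_2\,q_1q_2\tr(\nu_2A^{-1}\nu_1).
\]
Taking adjugates preserves traces and reverses products. It sends $\nu_i$ to $-\nu_i$ and $A^{-1}$ to $A/\det A$, where $\det A=q_1q_2$. Hence $\sigma(u)=\epsilon_1\epsilon_2u=-u$.
\end{proof}

For $\fd\mid\fD$, let $j(\fd)$ be the number of prime factors of $\fD/\fd$.

\begin{theorem}\label{identity}
Up to a unit of $\bar\Lambda$, we have
\[
f_D=\prod_{\fd\mid\fD}f_\fd^{\,(-2)^{j(\fd)}} .
\]
\end{theorem}

\begin{proof}
Put $V^b=\cZ^b_\fD(\Lambda)[1/2]$. The operators $s_v$ and $\omega_v$ act on it, and they commute with $\bT$ and $\sigma$. Define idempotents
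\[
e_v=\frac{1+s_v}{1+q_v^2},\qquad e'_v=\omega_ve_v\omega_v,\qquad e_\fd=\prod_{v\mid\fD/\fd}e_v .
\]
By the transfer, the kernel of the pullback $\cZ^b_\fd(\Lambda)\to\cZ^b_\fD(\Lambda)$ is killed by a power of $2$, and its image spans $e_\fd V^b$. The image is stable under $\bT$, because for $v\mid\fD/\fd$ the operator $z_v$ acts on it as $(1+s_v)\omega_v$. So $h_\sigma(\cZ^b_\fd(\Lambda))=h_\sigma(e_\fd V^b)$. In view of \eqref{euler}, it suffices to prove, for every $\fp$ and for $V=V^b$, that
\begin{equation}\label{goal}
h_{\omega\sigma}(V)=\sum_{\fd\mid\fD}(-2)^{j(\fd)}h_\sigma(e_\fd V).
\end{equation}

Both sides are additive in $V$. For $v\mid\fD$, consider the filtration
\[
0\subseteq e_vV\cap e'_vV\subseteq e_vV+e'_vV\subseteq V ,
\]
which is stable under all our operators. Its middle quotient $W$ equals $e_vW\oplus e'_vW$. The involution $\omega\sigma$ interchanges the two summands, so the left side of \eqref{goal} vanishes for $W$. The operator $\omega_v$ identifies the two summands $\sigma$-equivariantly, so the terms on the right side cancel in pairs. On the other two quotients we have $e_v=1$ and $e_v=0$, respectively.

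Doing this for each $v$ in turn, we may assume that every $e_v$ acts on $V$ as $0$ or $1$. After a further decomposition, every $\omega_v$ acts as a sign. Let $i$ be the number of $v$ with $e_v=1$. By the binomial theorem, the right side of \eqref{goal} is $(-1)^ih_\sigma(V)$.

From the definition of $z_v$ we get $z_v=\epsilon_v(1+q_v^2)$, where $\epsilon_v=\omega_v$ if $e_v=1$, and $\epsilon_v=-\omega_v$ if $e_v=0$. Since $K$ has no real place, $D$ is ramified at an even number of finite places. So $\omega=(-1)^i\prod\epsilon_v$, and the left side of \eqref{goal} is $(-1)^i\bigl(\prod\epsilon_v\bigr)h_\sigma(V)$.

If $\prod\epsilon_v=1$, the two sides agree. If $\prod\epsilon_v=-1$, then, as the number of factors is even, two of the $\epsilon_v$ differ. In that case both sides vanish by Lemma~\ref{unit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use Lemma~\ref{abutment} throughout.

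(a) If $\rb$ occurs in $H^1(Y_D;k)$, then $f_D$ is not a unit. By Theorem~\ref{identity}, some $f_\fd$ is not a unit, so $M_\fd\neq0$. Pullback to level $\fn\fD$ followed by transfer is multiplication by a non-zero integer on $M_\fd$, which has no $\varpi$-torsion. Hence $M_\fD\neq0$, and $\rb$ occurs in $H^1(Y_0(\fn\fD);k)$.

(b) Here $f_\fd$ is a unit for $\fd\neq\fD$, and $f_\fD$ is not. By Theorem~\ref{identity}, $f_D$ is not a unit. So $\rb$ occurs in $H^1(Y_0^D(\fn);k)$.
\end{proof}

\section{An example}\label{sec:example}

Let $K=\Q(\sqrt{-2})$, the field used for the two detailed computations in \cite{BLR} and for most of those in \cite{CV}. Here $3=\pi\bar\pi$ with $\pi=1+\sqrt{-2}$. Let $D$ be ramified at $\pi$ and $\bar\pi$. Theorem~\ref{main} applies to every level $\fn$ prime to $3$, including all powers of $\sqrt{-2}$. Theorem~\ref{identity} reads
\[
f_D\,f_{(\pi)}^2\,f_{(\bar\pi)}^2=f_{(3)}\,f_{(1)}^4
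\]
up to a unit. The exponents are those of the classical formula for the dimension of a space of newforms.

Thus every system of Hecke eigenvalues in the first mod $2$ cohomology of the compact orbifold $Y_0^D(\fn)$ is Eisenstein, or dihedral, or occurs in $H^1(\Gamma_0(3\fn);\overline{\F}_2)$, where $\Gamma_0(3\fn)\subset\PGL_2(\Z[\sqrt{-2}])$.

\end{document}
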